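\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.1cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Y}{\mathbf{Y}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Cay}{Cay}

\begin{document}

\title{Growth tightness and the entropy at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a proper action with a contracting element is growth tight if and only if its entropy at infinity is strictly smaller than its entropy. When this fails, the group has an infinite simple quotient of full growth rate. For orbit counting, it follows that growth tightness is equivalent to statistical convex-cocompactness. This is the converse of a theorem of Arzhantseva, Cashen and Tao and of Yang. As applications, a non-elementary hyperbolic manifold is growth tight for the Riemannian volume exactly when its volume is finite, and a finitely generated, torsion free, non-elementary Kleinian group is growth tight exactly when it is geometrically finite.
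\end{abstract}

\maketitle

\section{Introduction}

In 1997 Grigorchuk and de la Harpe \cite{GH} observed that a non-abelian free group, with its standard word metric, grows at a strictly larger exponential rate than any of its proper quotients. They called this property \emph{growth tightness}. Arzhantseva and Lysenok \cite{AL} established it for non-elementary hyperbolic groups. Sambusetti \cite{Sa} proved a Riemannian counterpart: the universal cover of a closed negatively curved manifold has larger volume entropy than any other normal cover.

For actions that are not cocompact the property can fail, and the positive results assume that few geodesics stay far from an orbit. Dal'Bo, Peign\'e, Picaud and Sambusetti \cite{DPPS2} proved growth tightness for geometrically finite groups with a parabolic gap. Arzhantseva, Cashen and Tao \cite{ACT} and Yang \cite{Ya} extended this to all \emph{statistically convex-cocompact} actions with a contracting element. In the opposite direction only special families of examples were available, and Arzhantseva, Cashen and Tao raised the problem of finding a condition that excludes growth tightness \cite[Section 0.1]{ACT}.

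In this article we solve this problem for actions with a contracting element, by a condition that is both necessary and sufficient. It is expressed in terms of the \emph{entropy at infinity}, and it covers orbit counting and Riemannian volume at the same time.

\subsection{Statements of the main results}
Let $G$ be a group that is not virtually cyclic, acting properly by isometries on a proper geodesic metric space $(X,d)$. Let $m$ be a $G$-invariant Radon measure on $X$, and let $o$ be a point of its support. The two main examples are the \emph{counting measure} $\sum_{f\in G}\delta_{fo}$ and the volume of a Riemannian manifold. We write $B(x,R)$ for closed balls and define the \emph{entropy} of a Borel set $A\subseteq X$ by
\[
h(A)=\limsup_{R\to\infty}\frac1R\log^+ m(A\cap B(o,R)).
\]
We assume throughout that $h(X)<\infty$. If $N$ is a normal subgroup of $G$, then $X/N$ inherits a metric and a measure, and hence an entropy $h(X/N)\le h(X)$ (see Section \ref{ss:growth}).

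\begin{definition}
The action is {\bf growth tight for $m$} if $h(X/N)<h(X)$ for every infinite normal subgroup $N$ of $G$. When no measure is mentioned, $m$ is the counting measure.
\end{definition}

\begin{definition}
Let $r>0$. An {\bf $r$-excursion} is a geodesic segment, possibly reduced to a point, that starts in $B(o,r)$ and whose interior points are at distance at least $r$ from $Go$. Let $E_r$ be the set of points at distance at most $2r$ from some $r$-excursion. The {\bf entropy at infinity} is
\[
h_\infty=\inf_{r>0}h(E_r).
\]
\end{definition}

Contracting elements are defined in Section \ref{ss:contr}. Examples are loxodromic isometries of Gromov hyperbolic spaces, rank one isometries of proper CAT(0) spaces, and pseudo-Anosov mapping classes acting on Teichm\"uller space. Our main result is the following.

\begin{theorem}\label{main1}
Suppose that $G$ contains a contracting element. Then the action is growth tight for $m$ if and only if
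\[
h_\infty<h(X).
\]
If $h_\infty=h(X)$, there is an infinite normal subgroup $N$ such that $G/N$ is an infinite simple group and $h(X/N)=h(X)$.
\end{theorem}

For the counting measure, $h(X)$ and $h(X/N)$ are the usual growth rates $\omega(G)$ and $\omega(G/N)$. Statistical convex-cocompactness is recalled in Section \ref{ss:contr}.

\begin{corollary}\label{cor:scc}
Suppose that $G$ contains a contracting element. The action is growth tight if and only if it is statistically convex-cocompact.
\end{corollary}

The contracting element cannot be dispensed with, even for free groups: in Proposition \ref{prop:example} we construct a growth tight action of the free group of rank two that is not statistically convex-cocompact. The next result gives a large family of actions that are not growth tight.

\begin{corollary}\label{cor:normal}
Suppose that $G$ contains a contracting element and is a normal subgroup of infinite index in a group $\Gamma$ acting properly by isometries on $X$. Then $G$ has an infinite normal subgroup $N$ such that $G/N$ is infinite and simple and $\omega(G/N)=\omega(G)$.
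\end{corollary}

For instance, the action of the Torelli group of a closed surface of genus at least two on Teichm\"uller space is not growth tight, although the action of the whole mapping class group is \cite{ACT}. Here pseudo-Anosov elements are contracting by \cite{Mi}.

\medskip\noindent
{\bf Application to hyperbolic manifolds.} In constant curvature the criterion of Theorem \ref{main1} reduces to two classical finiteness conditions.

\begin{theorem}\label{main2}
Let $\M=\Hyp^n/\Gamma$ be a non-elementary complete hyperbolic manifold.
\begin{enumerate}
\item If $\M$ has finite volume, every normal cover of $\M$ other than $\Hyp^n$ has volume entropy less than $n-1$. If $\M$ has infinite volume, it has a normal cover other than $\Hyp^n$ with infinite simple deck group and volume entropy $n-1$.
\item Suppose that $\Gamma<\mathrm{PSL}_2(\mathbb C)$ is finitely generated. Then its action on $\Hyp^3$ is growth tight if and only if $\Gamma$ is geometrically finite.
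\end{enumerate}
\end{theorem}

\begin{remark}
Part (1) does not extend to variable curvature. By Lemma \ref{lem:upper}, if $h(X)>\omega(G)$ then $h_\infty=h(X)$. There are finite volume manifolds of pinched negative curvature whose universal cover has volume entropy larger than the growth rate of the fundamental group \cite{DPPS1}. By Theorem \ref{main1}, these manifolds are not growth tight for the volume.
\end{remark}

\subsection{Motivation and previous works}
For the counting measure, $h_\infty$ is a variant of the complementary growth exponent of \cite{ACT} and of the entropy at infinity of Schapira and Tapie \cite{ST}. In negative curvature a gap between this quantity and the growth rate is known as \emph{strong positive recurrence}. The name comes from countable Markov shifts, where a connected graph is strongly positively recurrent exactly when all its proper subgraphs have smaller entropy (see \cite{Ru}). Corollary \ref{cor:scc} is an analogue of this characterization, with quotients in the role of subgraphs. For word metrics, Ding and Yang \cite{DY} recently proved that every finitely generated acylindrically hyperbolic group is growth tight.

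The closest earlier result is due to He, Liu and Yang \cite{HLY}. For every proper action with a contracting element they construct quotients whose growth rates converge to $\omega(G)$. They also remark that equality can be achieved when $G$ has a parabolic subgroup of full growth rate. Such groups come from the construction of Dal'Bo, Otal and Peign\'e \cite{DOP}, and together with $\ell^1$-products they are the general examples of non-tight actions listed in \cite{ACT}. Theorem \ref{main1} gives equality whenever there is no gap at infinity, and it needs no distinguished subgroup. It applies, for example, to degenerate Kleinian groups without parabolic elements.

Our proof builds on three known ideas. Yang \cite{Ya} observed that long excursions cannot follow the axis of a contracting element. He, Liu and Yang \cite{HLY} used projection complexes to embed sets that avoid such axes into small cancellation quotients. Osin \cite{Os1} and Hull \cite{Hu} obtained groups with prescribed properties by iterating small cancellation. The point here is that the whole set $E_r$ is bounded from the viewpoint of a single projection complex. It therefore survives infinitely many small cancellation steps, and so does its entropy. For the counting measure, the implication from a gap at infinity to growth tightness is the theorem of \cite{ACT,Ya}, which we use and do not reprove.

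\section{Preliminaries}

\subsection{Growth rates and quotient measures}\label{ss:growth}
For $f\in G$ set $|f|=d(o,fo)$. The \emph{growth rate} of a subset $T\subseteq G$ is
\[
\omega(T)=\limsup_{R\to\infty}\frac1R\log^+\#\{f\in T:|f|\le R\}.
\]
If $N$ is normal in $G$, we set $|fN|=\min_{\nu\in N}|f\nu|$ and define $\omega(G/N)$ by the same formula.

Let $p_N:X\to X/N$ be the projection. For the quotient metric, the ball of radius $R$ around $p_N(o)$ is $B_N(R)=p_N(B(o,R))$. Choose a continuous function $\psi\ge0$ on $X$ with $\sum_{\nu\in N}\psi(\nu x)=1$ for all $x$, and let $m_N$ be the image of $\psi\, m$ under $p_N$. This measure does not depend on $\psi$, and for every Borel set $A\subseteq X$ it satisfies
\begin{equation}\label{eq:unfold}
m(A)=\int_{X/N}\#\{\nu\in N:\nu x\in A\}\,dm_N(p_N(x)).
\end{equation}
In particular $m_N(p_N(A))\le m(A)$ for compact $A$. We define
\[
h(X/N)=\limsup_{R\to\infty}\frac1R\log^+m_N(B_N(R)).
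\]
If $m$ is the counting measure, then $m_N$ is the counting measure of $G/N$ and $h(X/N)=\omega(G/N)$. If $m$ is a Riemannian volume and $N$ acts freely, then $m_N$ is the volume of $X/N$.

An initial subsegment of an $r$-excursion is an $r$-excursion. Thus every point of $E_r$ lies within $2r$ of the endpoint of an $r$-excursion, and $E_r$ is closed by the Arzel\`a--Ascoli theorem.

\subsection{Contracting elements}\label{ss:contr}
Let $W\subseteq X$ be closed and non-empty. We denote by $\pi_W(x)$ the set of points of $W$ closest to $x$. For non-empty sets or points $A,A'$ we put
\[
d_W(A,A')=\diam(\pi_W(A)\cup\pi_W(A')).
\]
This quantity is symmetric and satisfies the triangle inequality. The set $W$ is \emph{$C$-contracting} if $\diam\pi_W(\alpha)\le C$ for every geodesic segment $\alpha$ with $d(\alpha,W)\ge C$. An element $g\in G$ is \emph{contracting} if $k\mapsto g^ko$ is a quasi-isometric embedding of $\mathbb Z$ whose image is $C$-contracting for some $C$.

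\begin{lemma}\label{lem:lip}
If $W$ is $C$-contracting, then $d_W(p,q)\le 3d(p,q)+2C$ for all $p,q\in X$.
\end{lemma}
\begin{proof}
If a geodesic from $p$ to $q$ stays at distance at least $C$ from $W$, then $d_W(p,q)\le C$. Otherwise both $p$ and $q$ are within $C+d(p,q)$ of $W$, and the triangle inequality gives the bound.
\end{proof}

Fix a contracting element $g$. Let $E(g)$ be the group of elements $f$ such that $f\langle g\rangle o$ is at finite Hausdorff distance from $\langle g\rangle o$. Define
\[
Y_0=E(g)o,\qquad \Y=\{fY_0:f\in G\}.
\]
Every member of $\Y$ is a subset of $Go$.

\begin{lemma}[{\cite[Lemma 2.11]{Ya}, \cite[Section 2]{HLY}}]\label{lem:axes}
The group $\langle g\rangle$ has finite index in $E(g)$. There is $C>0$ such that every $W\in\Y$ is $C$-contracting and $\diam\pi_W(Y)\le C$ for all distinct $W,Y\in\Y$.
\end{lemma}

From now on $C$ denotes this constant.

For $0<r\le r'$, let $\OO_{r,r'}$ be the set of $f\in G$ such that some geodesic from $B(o,r')$ to $B(fo,r')$ has all its interior points at distance at least $r$ from $Go$. Following \cite{Ya}, the action is \emph{statistically convex-cocompact} if $\omega(\OO_{r,r'})<\omega(G)$ for some $r$ and $r'$. We will need the following results. For finitely generated groups, the first one is also \cite[Theorem 6.3]{ACT}.

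\begin{theorem}[Yang \cite{Ya}]\label{thm:yang}
Suppose that $G$ contains a contracting element.
\begin{enumerate}
\item If the action is statistically convex-cocompact, then $\omega(G/N)<\omega(G)$ for every infinite normal subgroup $N$.
\item If the action is statistically convex-cocompact, then $\#\{f\in G:|f|\le R\}$ is comparable to $e^{\omega(G)R}$ for large $R$.
\item For every $s<\omega(G)$ there are $D>0$ and $T\subseteq G$ with $\omega(T)>s$ such that every geodesic from $o$ to a point of $To$ stays within distance $D$ of $Go$.
\end{enumerate}
\end{theorem}

Part (2) is contained in \cite[Theorem B]{Ya}. In part (3), $T$ is one of the free semigroups with contracting orbit given by \cite[Theorem A]{Ya}; contracting sets are quasi-convex.

\subsection{Acylindrical actions}
An isometric action of a group $H$ is \emph{acylindrical} if for every $\varepsilon>0$ there are $R$ and $k$ such that, whenever $d(x,y)\ge R$, at most $k$ elements of $H$ move both $x$ and $y$ by at most $\varepsilon$. An acylindrical action on a Gromov hyperbolic space is \emph{non-elementary} if it has two independent loxodromic elements. We use the following facts about a group $H$ acting acylindrically on a hyperbolic space.
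\begin{itemize}
\item[(A1)] If the orbits are unbounded and $H$ is not virtually cyclic, the action is non-elementary \cite[Theorem 1.1]{Os2}.
\item[(A2)] If the action is non-elementary, so is the action of every infinite normal subgroup \cite[Lemma 7.1]{Os2}.
\item[(A3)] Every loxodromic element $s$ lies in a unique maximal virtually cyclic subgroup $E(s)$, which contains all elements commuting with a non-zero power of $s$ \cite[Lemma 6.5 and Corollary 6.6]{DGO}.
\item[(A4)] If the action is non-elementary, then $H$ is SQ-universal \cite[Theorem 8.1]{DGO}. In particular, if $H$ is countable, it is not simple.
\end{itemize}

The next statement summarizes what we need about projection complexes.

\begin{theorem}[\cite{BBF,BBFS}]\label{thm:pc}
For every $L>0$ there is a connected $G$-invariant graph $\PP$ with vertex set $\Y$ such that:
\begin{enumerate}
\item $\PP$ is unbounded and hyperbolic, and $G$ acts acylindrically on it;
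\item two distinct vertices $Y,Z$ are adjacent whenever $d_W(Y,Z)\le L$ for all $W\in\Y\setminus\{Y,Z\}$.
\end{enumerate}
\end{theorem}

Here $\PP$ is the projection complex of $\Y$ with a parameter that is large compared with $L$. Its edges are defined by distances that differ from $d_W$ by a uniformly bounded amount, which gives (2). Property (1) holds for all large values of the parameter; for families of contracting axes it is recorded in \cite[Section 4]{HLY} and \cite[Section 1.3]{DY}.

Let $\A$ be a generating set of $H$, possibly infinite. Following Hull, a subgroup $S$ is \emph{suitable with respect to $\A$} if $\Cay(H,\A)$ is hyperbolic, $H$ acts acylindrically on it, the action of $S$ is non-elementary, and $S$ normalizes no non-trivial finite subgroup of $H$.

\begin{theorem}[{\cite[Theorem 7.1]{Hu}}]\label{thm:hull}
Let $S\le H$ be suitable with respect to $\A$, let $t\in H$ and let $R\in\mathbb N$. There are an epimorphism $\phi:H\to H'$ and a generating set $\A'\supseteq\phi(\A)$ of $H'$ such that $\phi$ is injective on the ball of radius $R$ of $\Cay(H,\A)$ around the identity, $\phi(t)\in\phi(S)$, and $\phi(S)$ is suitable with respect to $\A'$.
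\end{theorem}

\section{Simple quotients}\label{sec:simple}

We call a pair $(H,\A)$ \emph{admissible} if $H$ itself is suitable with respect to $\A$. This means that $H$ acts acylindrically and non-elementarily on the hyperbolic graph $\Cay(H,\A)$ and has no non-trivial finite normal subgroup. If some subgroup is suitable with respect to $\A$, then $(H,\A)$ is admissible. The following converse is standard, and we include the short proof.

\begin{lemma}\label{lem:suitable}
If $(H,\A)$ is admissible, every non-trivial normal subgroup $S$ of $H$ is suitable with respect to $\A$.
\end{lemma}
\begin{proof}
The group $S$ is infinite, so its action is non-elementary by (A2). Let $F$ be the intersection of the groups $E(s)$ over all loxodromic $s\in S$. It is normal in $H$. If $s$ and $s'$ are independent, then $E(s)\cap E(s')$ is finite, since otherwise $s$ and $s'$ would have a common non-trivial power. Hence $F$ is finite, and therefore trivial. A finite subgroup normalized by $S$ is centralized by a positive power of every element of $S$, so it is contained in $F$ by (A3).
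\end{proof}

\begin{lemma}\label{lem:simple}
Let $(H,\A)$ be admissible, with $H$ countable. There is an infinite normal subgroup $N$ of $H$ such that $H/N$ is simple and the projection $H\to H/N$ is injective on $\A\cup\{1\}$.
\end{lemma}
\begin{proof}
Enumerate $H\times H$ as $(s_k,t_k)_{k\ge1}$. Starting from $(H_0,\A_0)=(H,\A)$, we construct admissible pairs $(H_k,\A_k)$ and epimorphisms $H_{k-1}\to H_k$. We use the same letter for an element of $H$ and for its images.

If $s_k$ is trivial in $H_{k-1}$, set $(H_k,\A_k)=(H_{k-1},\A_{k-1})$. Otherwise its normal closure $S$ is suitable by Lemma \ref{lem:suitable}. Let $(H_k,\A_k)$ be given by Theorem \ref{thm:hull} applied to $S$, $t_k$ and $R=2$. This pair is admissible because it has a suitable subgroup, and $t_k$ belongs to the normal closure of $s_k$ in $H_k$.

Let $N$ be the union of the kernels of the maps $H\to H_k$. At every step, $\A_{k-1}\cup\{1\}$ is sent injectively into $\A_k\cup\{1\}$. Hence $\A\cup\{1\}$ injects into $H/N$, and in particular $H/N$ is non-trivial. If $s\in H\setminus N$, then $s$ is non-trivial in every $H_k$, so its normal closure in $H/N$ contains every $t\in H$. Thus $H/N$ is simple. By (A4) the subgroup $N$ is non-trivial, and it is infinite because $(H,\A)$ is admissible.
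\end{proof}

We now return to the action of $G$ on $X$, and to the family $\Y$ associated with a contracting element $g$. For $L>0$ define
\[
V_L=\{x\in X: d_W(o,x)\le L\text{ for all }W\in\Y\}.
\]
The following proposition is the main tool of the article.

\begin{proposition}\label{prop:survive}
For every $L>0$ there is an infinite normal subgroup $N$ of $G$ such that $G/N$ is infinite and simple, and $h(X/N)\ge h(A)$ for every Borel set $A\subseteq V_L$.
\end{proposition}
\begin{proof}
\emph{Step 1: an admissible pair.} Let $F$ be a finite normal subgroup of $G$. For $f\in F$ we have $d(fg^ko,g^ko)=|g^{-k}fg^k|\le\max_{f'\in F}|f'|$, so $F\subseteq E(g)$. Finite subgroups of the virtually cyclic group $E(g)$ have bounded order. Therefore $G$ has a largest finite normal subgroup $K$. Since $K$ is normal and contained in $E(g)$, it fixes every member of $\Y$. The group $H=G/K$ is countable, is not virtually cyclic, and has no non-trivial finite normal subgroup.

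Let $\PP$ be the graph given by Theorem \ref{thm:pc} for the constant $2L+2C$. The group $H$ acts on $\PP$ acylindrically, and transitively on the vertices. Define
\[
\A=\{f\in H: d_\PP(Y_0,fY_0)\le1\}.
\]
Since $\PP$ is connected, $\A$ generates $H$. The word length of $f$ equals $d_\PP(Y_0,fY_0)$, unless $f$ fixes $Y_0$, in which case it is at most $1$. Hence $f\mapsto fY_0$ is an equivariant quasi-isometry from $\Cay(H,\A)$ to $\PP$. It follows that $\Cay(H,\A)$ is hyperbolic and unbounded, and that $H$ acts acylindrically on it. By (A1), the pair $(H,\A)$ is admissible.

Let $N$ be the preimage in $G$ of the subgroup given by Lemma \ref{lem:simple}. It is infinite and $G/N$ is simple. Moreover $G/N$ is infinite, because $\A$ contains the infinite group $E(g)/K$.

\emph{Step 2: the projection is boundedly many-to-one on $V_L$.} Let $\nu\in N$, and suppose that both $x$ and $\nu x$ belong to $V_L$. For every $W\in\Y$,
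\[
d_W(o,\nu o)\le d_W(o,\nu x)+d_W(\nu x,\nu o)=d_W(o,\nu x)+d_{\nu^{-1}W}(x,o)\le 2L.
\]
Since $o\in Y_0$, Lemma \ref{lem:axes} gives $d_W(Y_0,\nu Y_0)\le 2L+2C$ for all $W\in\Y\setminus\{Y_0,\nu Y_0\}$. Thus $Y_0$ and $\nu Y_0$ are equal or adjacent in $\PP$, and the image of $\nu$ in $H$ belongs to $\A$. As $\A\cup\{1\}$ injects into $G/N$, we conclude that $\nu\in K$. Therefore
\[
\#\{\nu\in N:\nu x\in V_L\}\le\#K\qquad\text{for every }x\in X.
\]
If $A\subseteq V_L$ is a Borel set, formula \eqref{eq:unfold} now yields
\[
m(A\cap B(o,R))\le \#K\cdot m_N(B_N(R))
\]
for every $R$. Hence $h(A)\le h(X/N)$.
\end{proof}

\section{Proof of Theorem \ref{main1}}

The proof has two parts. We first bound the entropy of every quotient from above, which shows that a gap at infinity implies growth tightness. We then construct a quotient whose entropy is at least $h_\infty$. The section ends with the example announced in the introduction.

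\subsection{The upper bound}

\begin{lemma}\label{lem:compare}
We have $\omega(G)\le h(X)$, and $\omega(\OO_{r,r})\le h(E_r)$ for every $r>0$.
\end{lemma}
\begin{proof}
The balls $B(fo,r)$, $f\in G$, all have the same measure $c$, and $c>0$ because $o$ is in the support of $m$. A point of $X$ lies in at most $k=\#\{f:|f|\le2r\}$ of them. If $f\in\OO_{r,r}$, some $r$-excursion ends in $B(fo,r)$, so $B(fo,r)\subseteq E_r$. Hence
\[
c\cdot\#\{f\in\OO_{r,r}:|f|\le R\}\le k\cdot m(E_r\cap B(o,R+r)).
\]
This proves the second inequality. The first one follows in the same way, with $G$ and $X$ in place of $\OO_{r,r}$ and $E_r$.
\end{proof}

The next estimate cuts a geodesic at its last visit to a neighborhood of the orbit, in the spirit of \cite[Section 6]{ACT}.

\begin{lemma}\label{lem:upper}
For every normal subgroup $N$ of $G$, including the trivial one, and every $r>0$,
\[
h(X/N)\le\max\{\omega(G/N),h(E_r)\}.
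\]
\end{lemma}
\begin{proof}
Let $x\in B(o,R)$. On a geodesic from $o$ to $x$, let $p$ be the last point with $d(p,Go)\le r$, and choose $f\in G$ with $d(p,fo)\le r$. The image under $f^{-1}$ of the subsegment from $p$ to $x$ is an $r$-excursion. Thus $f^{-1}x\in E_r$, and
\[
|fN|+d(o,f^{-1}x)\le (d(o,p)+r)+(r+d(p,x))\le R+2r.
\]
For $A\subseteq X$, the set $p_N(fA)$ depends only on the coset $fN$. We obtain
\[
B_N(R)\subseteq\bigcup_{fN\in G/N}p_N\Big(f\big(E_r\cap B(o,R+2r-|fN|)\big)\Big).
\]
Let $s>\max\{\omega(G/N),h(E_r)\}$. There is $c>0$ such that $m(E_r\cap B(o,u))\le ce^{su}$ for all real $u$. Therefore
\[
m_N(B_N(R))\le c\,e^{s(R+2r)}\sum_{fN\in G/N}e^{-s|fN|}.
\]
The series converges, so $h(X/N)\le s$.
\end{proof}

\begin{proof}[Proof that $h_\infty<h(X)$ implies growth tightness]
Choose $r$ with $h(E_r)<h(X)$. Lemma \ref{lem:upper} for the trivial subgroup gives $h(X)\le\omega(G)$. By Lemma \ref{lem:compare},
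\begin{equation}\label{eq:scc}
\omega(\OO_{r,r})\le h(E_r)<h(X)=\omega(G).
\end{equation}
Thus the action is statistically convex-cocompact. If $N$ is an infinite normal subgroup, then $\omega(G/N)<\omega(G)=h(X)$ by Theorem \ref{thm:yang}(1). Lemma \ref{lem:upper} now gives $h(X/N)<h(X)$.
\end{proof}

\subsection{The lower bound}

\begin{lemma}\label{lem:exc}
If $r\ge C$, then $E_r\subseteq V_{15r}$.
\end{lemma}
\begin{proof}
Let $x\in E_r$ and $W\in\Y$. There is an $r$-excursion from a point $p$ to a point $q$ with $d(o,p)\le r$ and $d(q,x)\le2r$. If $p\ne q$, then by continuity the whole excursion is at distance at least $r\ge C$ from $Go$, which contains $W$. Hence $d_W(p,q)\le C$. If $p=q$, then $d_W(p,q)\le2C$ by Lemma \ref{lem:lip}. In both cases Lemma \ref{lem:lip} gives
\[
d_W(o,x)\le d_W(o,p)+d_W(p,q)+d_W(q,x)\le(3r+2C)+2C+(6r+2C)\le15r.\qedhere
\]
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main1}]
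Let $N$ be given by Proposition \ref{prop:survive} for $L=15C$. It is infinite, and $G/N$ is infinite and simple. By Lemma \ref{lem:exc},
\[
h_\infty\le h(E_C)\le h(X/N)\le h(X).
\]
If $h_\infty=h(X)$, then $h(X/N)=h(X)$, and the action is not growth tight for $m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:scc}]
A statistically convex-cocompact action is growth tight by Theorem \ref{thm:yang}(1). Conversely, if the action is growth tight, then $h_\infty<h(X)$ for the counting measure by Theorem \ref{main1}. Inequality \eqref{eq:scc} then shows that it is statistically convex-cocompact.
\end{proof}

\subsection{The role of the contracting element}
In the following example the long excursions carry the full growth rate, but every proper quotient kills all the sufficiently long ones.

\begin{proposition}\label{prop:example}
The free group $F$ of rank two has a proper isometric action on a proper geodesic space, with $\omega(F)=3$, that is growth tight and is not statistically convex-cocompact.
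\end{proposition}
\begin{proof}
Enumerate the non-trivial elements of $F=\langle a,b\rangle$ as $w_1,w_2,\dots$, and let $N_k$ be the intersection of the normal closures of $w_1,\dots,w_k$. Two non-trivial normal subgroups of $F$ cannot commute, so they intersect non-trivially. Hence every $N_k$ is infinite.

Let $X_0$ be the Cayley graph of $F$ with a ray $\{f\}\times[0,\infty)$ attached at each vertex $f$, and let $o$ be the identity vertex. Suppose that the locally finite metric graph $X_{k-1}$ has been constructed. Choose $T_k\subseteq N_k$ with
\[
\#T_k=\lfloor2^{-k-3}e^{3k^2}\rfloor,\qquad d_{X_{k-1}}(o,to)>k^2+2k\quad\text{for all }t\in T_k.
\]
To obtain $X_k$, add an edge of length $k^2$ from $(f,k)$ to $(ft,k)$ for every $f\in F$ and $t\in T_k$. We say that these edges have level $k$. The union $X$ of the $X_k$ is a locally finite graph with edges of length at least one, so it is proper and geodesic, and $F$ acts properly on it. Define the height to be $0$ on the Cayley graph, $u$ at $(f,u)$, and $k$ on the edges of level $k$. This function is $1$-Lipschitz and vanishes on $Fo$.

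Give weight $1$ to the letters $a^{\pm1},b^{\pm1}$ and weight $k^2$ to the letters in $T_k^{\pm1}$. A geodesic from $o$ to $fo$ spells a word that represents $f$ and has weight at most $|f|$. Since
\begin{equation}\label{eq:weights}
4e^{-3}+2\sum_{k\ge1}\#T_k\,e^{-3k^2}\le4e^{-3}+\tfrac14<1,
\end{equation}
the series $\sum_fe^{-3|f|}$ converges. Thus $\omega(F)\le3$.

Let $t\in T_k$. A path from $o$ to $to$ that crosses an edge of level at least $k$ has length at least $k^2+2k$, and every path from $o$ to $to$ in $X_{k-1}$ is longer than that. So the path that climbs to $(1,k)$, crosses to $(t,k)$ and descends is a geodesic, and $|t|=k^2+2k$. Its part at height at least $r'$ shows that $T_k\subseteq\OO_{r,r'}$ whenever $k\ge r'\ge r$. Hence $\omega(\OO_{r,r'})=\omega(F)=3$ for all $r\le r'$, and the action is not statistically convex-cocompact.

Finally, a non-trivial normal subgroup $N$ contains some $w_i$, and hence all the sets $T_k$ with $k\ge i$. Every coset $fN$ is therefore represented by a word of weight at most $|fN|$ in the finitely many remaining letters. By \eqref{eq:weights} and continuity, there is $s<3$ with $4e^{-s}+2\sum_{k<i}\#T_k\,e^{-sk^2}<1$. It follows that $\omega(F/N)\le s<3$.
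\end{proof}

\section{Normal subgroups and hyperbolic manifolds}

In this section we prove Corollary \ref{cor:normal} and Theorem \ref{main2}.

\begin{proof}[Proof of Corollary \ref{cor:normal}]
Let $m$ be the counting measure of $G$. By Proposition \ref{prop:survive}, it suffices to show that $h(V_{13C}\cap Go)\ge s$ for every $s<\omega(G)$. Let $T$ and $D$ be given by Theorem \ref{thm:yang}(3). Since $\Gamma$ acts properly and $G$ has infinite index, there is $\gamma\in\Gamma$ with $d(\gamma o,Go)\ge D+C$. After multiplying $\gamma$ on the left by an element of $G$, we may assume that $d(\gamma o,Go)=d(\gamma o,o)$.

Let $W\in\Y$. On a geodesic from $o$ to $\gamma o$, the point at time $u$ is at distance exactly $u$ from $Go$. Apply Lemma \ref{lem:lip} to the initial part of length $C$, and the contracting property to the rest. This gives
\begin{equation}\label{eq:leg}
d_W(o,\gamma o)\le6C\qquad\text{for all }W\in\Y.
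\end{equation}
Now let $t\in T$ and $t'=\gamma t\gamma^{-1}\in G$. A geodesic from $\gamma o$ to $\gamma to=t'\gamma o$ stays within $D$ of $\gamma Go=G\gamma o$, and so at distance at least $C$ from $Go$. Hence $d_W(\gamma o,t'\gamma o)\le C$. Using \eqref{eq:leg} for $W$ and for $t'^{-1}W$, we obtain
\[
d_W(o,t'o)\le d_W(o,\gamma o)+d_W(\gamma o,t'\gamma o)+d_W(t'\gamma o,t'o)\le13C.
\]
Thus $\gamma T\gamma^{-1}o\subseteq V_{13C}\cap Go$. Since $|t'|\le|t|+2d(o,\gamma o)$, this set has entropy at least $\omega(T)>s$.
\end{proof}

Now let $\M=\Hyp^n/\Gamma$ be as in Theorem \ref{main2}. The group $\Gamma$ is torsion free, is not virtually cyclic, and contains loxodromic elements, which are contracting. Let $(\varphi_t)$ be the geodesic flow and $\lambda$ the Liouville measure, and write $\pi(v)$ for the foot point of a vector $v$. We will use the Howe--Moore theorem \cite{HM} in the following form. If $\M$ is orientable and has infinite volume, the matrix coefficients of $\mathrm{Isom}^+(\Hyp^n)$ on $L^2(\Gamma\backslash\mathrm{Isom}^+(\Hyp^n))$ tend to zero at infinity. Passing to the orientation cover if necessary, it follows that
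\begin{equation}\label{eq:hm}
\lambda(\varphi_tU\cap U)\to0\quad\text{as }t\to\infty
\end{equation}
whenever $\M$ has infinite volume and $U\subseteq T^1\M$ has finite measure.

\begin{proof}[Proof of Theorem \ref{main2}(1)]
Let $m$ be the volume of $\Hyp^n$, so that $h(\Hyp^n)=n-1$. By Theorem \ref{main1}, we have to show that $h_\infty<n-1$ if and only if $\M$ has finite volume.

Suppose that $\M$ has finite volume. There is a locally finite $\Gamma$-invariant family of disjoint open horoballs, possibly empty, on whose complement $\Gamma$ acts cocompactly. Choose $r$ so large that every point of this complement is at distance less than $r$ from $\Gamma o$. An $r$-excursion that is not a point lies in a single horoball of the family, and this horoball meets $B(o,r)$. Hence $E_r$ is contained in the union of $B(o,3r)$ and finitely many horoballs. In upper half-space coordinates $(z,y)$ with $o=(0,1)$, the ball $B(o,R)$ is contained in $\{|z|^2\le ye^R\}$. Its intersection with the horoball $\{y\ge c\}$ therefore has volume at most a constant times
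\[
\int_c^\infty(ye^R)^{(n-1)/2}\,y^{-n}\,dy=O(e^{(n-1)R/2}).
\]
Thus $h_\infty\le(n-1)/2$.

Conversely, suppose that $h(E_r)<n-1$ for some $r$. We argue as in Kac's lemma on return times. Let $A_0$ be the set of unit vectors with foot point in $B(o,r+1)$, and for $k\ge1$ put
\[
A_k=\{v\in A_0:\pi(\varphi_uv)\in E_r\text{ for all }u\in[k-1,k]\}.
\]
Using polar coordinates around each point of $B(o,r+1)$, we find
\[
\lambda(A_k)\int_{k-1}^k\sinh^{n-1}(u)\,du\le\vol(B(o,r+1))\cdot\vol(E_r\cap B(o,r+1+k)).
\]
Since $h(E_r)<n-1$, it follows that $\sum_k\lambda(A_k)<\infty$.

Let $B\subseteq\M$ be the image of $B(o,r)$. Let $U\subseteq T^1\M$ be the set of vectors $w$ such that $\pi(\varphi_{-t}w)\in B$ for some $t\ge0$. Given $w\in U$, take the least such $t$, and lift $\varphi_{-t}w$ to a vector $v$ with foot point in $B(o,r)$. The segment $\{\pi(\varphi_uv):0\le u\le t\}$ is an $r$-excursion. If $k=\lfloor t\rfloor$, then $\varphi_{t-k}v\in A_k$, so $w$ belongs to the projection of $\varphi_kA_k$. Therefore
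\[
0<\lambda(U)\le\sum_{k\ge0}\lambda(A_k)<\infty.
\]
Since $\varphi_tU\subseteq U$ for $t\ge0$, we have $\lambda(\varphi_tU\cap U)=\lambda(U)$ for all $t\ge0$. By \eqref{eq:hm}, $\M$ has finite volume.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(2)]
In constant curvature, every parabolic subgroup of $\Gamma$ has smaller growth rate than $\Gamma$ (see \cite{DOP}). Hence a geometrically finite group is growth tight by \cite{DPPS2}.

Suppose that $\Gamma$ is geometrically infinite. Then $\M$ has infinite volume, and it is topologically tame \cite{Ag,CG}. By Canary's theorem \cite{Ca} the bottom of its spectrum is zero, so $\omega(\Gamma)=2$ by Sullivan's formula \cite{Su}.

We bound the number of orbit points by the usual mixing argument. Let $\mathsf G=\mathrm{PSL}_2(\mathbb C)$, with the Haar measure that projects to the volume of $\Hyp^3$. The function $\Phi(\Gamma x)=\#\{\gamma\in\Gamma:d(\gamma xo,o)\le1\}$ belongs to $L^2(\Gamma\backslash\mathsf G)$. Unfolding gives
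\begin{align*}
\int_{\{x\in\mathsf G\,:\,d(o,xo)\le R+2\}}\langle\Phi(\,\cdot\,x),\Phi\rangle\,dx
&=\sum_{\gamma\in\Gamma}\int_{B(o,1)}\vol\big(B(\gamma o,1)\cap B(p,R+2)\big)\,dp\\
&\ge\vol(B(o,1))^2\cdot\#\{\gamma\in\Gamma:|\gamma|\le R\}.
\end{align*}
By the Howe--Moore theorem the left-hand side, divided by $e^{2R}$, tends to zero. So the conclusion of Theorem \ref{thm:yang}(2) fails, and the action is not statistically convex-cocompact. By Corollary \ref{cor:scc}, it is not growth tight.
\end{proof}

\end{document}
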